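\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,bbm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\AF}{\mathbb{A}_F}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\one}{\mathbbm{1}}

\title[Exceptional zeros of symmetric cube and triple product $L$-functions]{Exceptional zeros of symmetric cube\\ and triple product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a non-dihedral cuspidal automorphic representation of $\GL_2$ over an arbitrary number field. We show that no twist of the symmetric cube $L$-function of $\pi$ has a Landau--Siegel zero. The constant in the zero-free region is absolute and effective, and the result is new for Hecke--Maass forms of level one. This settles the last open case for $\GL_2\times\GL_3$ Rankin--Selberg $L$-functions. It also eliminates Landau--Siegel zeros for the Rankin triple $L$-functions of non-dihedral cusp forms over every cubic \'etale algebra.
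\end{abstract}

\maketitle

\section{Introduction and main results}

Fix a number field $F$ with adele ring $\AF$, and write $\fF_n$ for the set of unitary cuspidal automorphic representations of $\GL_n(\AF)$. Each $\pi\in\fF_n$ has a standard $L$-function $L(s,\pi)$, a contragredient $\widetilde\pi$, a central character $\omega_\pi$, and an analytic conductor $C(\pi)$. Under the generalized Riemann hypothesis, $L(s,\pi)$ has no zeros to the right of $\re(s)=\frac12$. Unconditionally, it has none with $\re(s)\geq1$ \cite{JS}, and the method of de la Vall\'ee Poussin gives a constant $c=c(n)>0$ such that the interval
\begin{equation}
\label{eqn:ZFR}
\sigma\geq 1-c/\log C(\pi)
\end{equation}
contains at most one zero. Such a zero is called an \emph{exceptional zero}, or a Landau--Siegel zero. We say that the members of a family of $L$-functions have \emph{no exceptional zero} if none of them vanishes in \eqref{eqn:ZFR}, for some effectively computable $c>0$ depending only on the degree. When an $L$-function is built from several representations, $C(\pi)$ is replaced by the product of their conductors.

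Hoffstein and Ramakrishnan \cite{HR} showed that the automorphy of tensor products would rule out exceptional zeros for every $\pi\in\fF_n$ with $n\geq2$. Without this hypothesis, the zero-free intervals known for a general self-dual $\pi\in\fF_n$ with $n\geq4$ are much shorter than \eqref{eqn:ZFR}. Brumley \cite{Brumley} obtained an effective interval whose length is a fixed negative power of $C(\pi)$. Thorner \cite{ThornerPower} recently obtained the length $c(n,F,\varepsilon)C(\pi)^{-\varepsilon}$ for every $\varepsilon>0$, with an ineffective constant.

More is known in small rank and for lifts from $\GL_2$. For $\pi\in\fF_2$ and $m\leq4$, the symmetric power $\Sym^m\pi$ is an automorphic representation of $\GL_{m+1}(\AF)$ \cite{GJ,KS,Kim}. We call $\pi\in\fF_2$ \emph{dihedral} if $\pi\otimes\psi=\pi$ for some $\psi\in\fF_1$ other than the trivial character $\one$. The notation $\pi\sim\pi'$ means that $\pi'$ is a twist of $\pi$ by an element of $\fF_1$.

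\begin{proposition}
\label{prop:list}
There is no exceptional zero in each of the following cases.
\begin{enumerate}[(i)]
\item \cite{HR,Watt} $L(s,\pi)$, for $\pi\in\fF_n$ with $\pi\neq\widetilde\pi$.
\item \cite{Banks,HL,HR} $L(s,\pi)$, for $\pi\in\fF_2\cup\fF_3$.
\item \cite{Luo} $L(s,\pi)$, for $\pi\in\fF_n$ with $\pi\otimes\psi=\pi$ for some $\psi\neq\one$.
\item \cite{Luo} $L(s,\pi\times\pi')$, for $(\pi,\pi')\in\fF_2\times\fF_3$ with $\pi'\not\sim\Sym^2\pi$.
\item \cite[Theorem 1.3]{TZ} (see also \cite{Zhao}) $L(s,\pi_1\times\pi_2\times\pi_3)$, for non-dihedral $\pi_1,\pi_2,\pi_3\in\fF_2$ with $\pi_i\not\sim\pi_j$ when $i\neq j$.
\item \cite{RW,Thorner33,TZ} $L(s,\Sym^4\pi\otimes\chi)$, for $(\pi,\chi)\in\fF_2\times\fF_1$ with $\Sym^4\pi$ cuspidal.
\end{enumerate}
\end{proposition}

This list covers the first, second and fourth symmetric powers, but not the third. The same gap accounts for the hypothesis in (iv), since
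\begin{equation}
\label{eqn:12}
L(s,\pi\times(\Sym^2\pi\otimes\chi))=L(s,\Sym^3\pi\otimes\chi)\,L(s,\pi\otimes\omega_\pi\chi).
\end{equation}
We close this gap.

\begin{theorem}
\label{thm:main}
There is an absolute, effectively computable constant $c_1>0$ with the following property. Let $(\pi,\chi)\in\fF_2\times\fF_1$ and $\Pi=\Sym^3\pi\otimes\chi$. If $\pi$ is not dihedral, then
\[
L(\sigma,\Pi)\neq0,\qquad \sigma\geq1-c_1/\log C(\Pi).
\]
If $\pi$ is dihedral, then any zero in this interval is a zero of $L(s,\psi)$ for a real character $\psi\in\fF_1$ that is an isobaric summand of $\Pi$.
\end{theorem}

Now let $E=\prod_iE_i$ be an \'etale $F$-algebra of degree $3$, and let $\pi=\bigotimes_i\pi_i$ be a unitary cuspidal representation of $\GL_2(\mathbb{A}_E)$. Put $C(\pi)=\prod_iC(\pi_i)$. Tensor induction of the local parameters of $\pi$ defines an Euler product $L(s,\pi,\As)$ of degree $8$ over $F$. This is the Rankin triple $L$-function of \cite{PSR}. For $E=F^3$, it is $L(s,\pi_1\times\pi_2\times\pi_3)$.

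\begin{theorem}
\label{thm:products}
There is an absolute, effectively computable constant $c_2>0$ such that the following hold.
\begin{enumerate}[(a)]
\item For every $(\pi,\pi')\in\fF_2\times\fF_3$, we have $L(\sigma,\pi\times\pi')\neq0$ when $\sigma\geq1-c_2/\log(C(\pi)C(\pi'))$.
\item Let $E$ and $\pi=\bigotimes_i\pi_i$ be as above, with no $\pi_i$ dihedral. Then $L(\sigma,\pi,\As)\neq0$ when $\sigma\geq1-c_2/\log C(\pi)$.
\end{enumerate}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item For regular algebraic $\pi$ over a totally real field, all symmetric powers are automorphic \cite{NT}, and Thorner \cite{ThornerST} used this to eliminate their exceptional zeros. Theorem \ref{thm:main} places no condition on $F$ or on the archimedean components of $\pi$.
\item Applying Theorem \ref{thm:main} to $\chi|\cdot|^{it}$ gives a full zero-free region. For non-dihedral $\pi$ and some absolute $c_3>0$,
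\[
L(\sigma+it,\Sym^3\pi\otimes\chi)\neq0,\qquad \sigma\geq1-c_3/\log\big(C(\pi)C(\chi)(|t|+3)^{[F:\mathbb{Q}]}\big).
\]
\item For $F=\mathbb{Q}$, the recent preprint \cite{OpenAI} excludes exceptional zeros of real Dirichlet characters, which would remove the exception in the dihedral case. We do not use that work.
\item The usual comparison of zeros and poles cannot prove Theorem \ref{thm:main} from the Rankin--Selberg $L$-functions of the first four symmetric powers and their evident factorizations; see Section \ref{subsec:earlier}. The additional input is an Eisenstein series in two variables on the split group $E_8$.
\item The argument uses the representations $\pi$ and $\Sym^2\pi$ as well as $\Sym^3\pi$. It does not treat a general symplectic element of $\fF_4$.
\end{enumerate}
\end{remarks}

\section{Analytic properties of $L$-functions and Eisenstein series}

For a finite place $v$ of $F$, let $q_v$ be the size of the residue field. Our $L$-functions are Euler products over the finite places, and $L^S$ omits the places in $S$. Implied constants are effective and depend only on the degrees of the representations involved.

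\subsection{Standard and Rankin--Selberg $L$-functions}

Let $D_F$ be the absolute discriminant of $F$. For $\pi\in\fF_n$, let $N_\pi$ be the norm of its conductor and let $\mu_{j,\pi}(v)$ be its archimedean parameters. Then
\[
C(\pi)=D_F^nN_\pi\prod_{v\mid\infty}\prod_{j=1}^n(3+|\mu_{j,\pi}(v)|)^{[F_v:\mathbb{R}]}.
\]
The same formula defines the conductor of an isobaric sum or of a Rankin--Selberg product. It is multiplicative in direct sums of local parameters. By \cite{BH} and \cite[Lemma A.1]{Watt},
\begin{equation}
\label{eqn:BH}
\log C(\pi\times\pi')\ll\log(C(\pi)C(\pi')).
\end{equation}

Let $\pi\in\fF_n$ and $\pi'\in\fF_{n'}$ have central characters of finite order. We use the following facts from \cite{JPSS,JS2,MW89,Shahidi}. The Dirichlet series for $\log L(s,\pi\times\pi')$ converges absolutely when $\re(s)>1$. The function $L(s,\pi\times\pi')$ has no zeros with $\re(s)\geq1$. It is entire unless $\pi'=\widetilde\pi$, in which case its only pole is a simple pole at $s=1$. After the archimedean factors are included, it satisfies a functional equation relating $(s,\pi,\pi')$ to $(1-s,\widetilde\pi,\widetilde\pi')$.

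\subsection{Real zeros}

The next lemma goes back to Goldfeld, Hoffstein and Lieman \cite[Appendix]{HL} and to \cite{HR}. For uniformity in $F$, see \cite[Lemmas 2.2 and 2.3]{TZ}.

\begin{lemma}
\label{lem:GHL}
Let $\pi_1,\dots,\pi_r$ be distinct cuspidal representations with trivial central characters. There is an effectively computable $c>0$, depending only on $r$ and their degrees, such that $\prod_{i,j}L(s,\pi_i\times\widetilde\pi_j)$ has at most $r$ real zeros, counted with multiplicity, in the interval $\sigma\geq1-c/\log\prod_iC(\pi_i)$.
\end{lemma}

\subsection{Symmetric power lifts}

Let $V_m$ be the irreducible representation of $\SL_2(\mathbb{C})$ of dimension $m+1$. Its character at $\mathrm{diag}(t,t^{-1})$ is $U_m(t+t^{-1})$ for a monic polynomial $U_m\in\mathbb{Z}[X]$ of degree $m$. The $U_m$ are orthonormal for the measure $d\mu_{ST}=\frac1{2\pi}\sqrt{4-X^2}\,dX$ on $[-2,2]$.

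\begin{lemma}[\cite{GJ,Kim,KS,KScusp}]
\label{lem:sym}
Let $\pi\in\fF_2$. For $m\leq4$, the lift $\Sym^m\pi$ is an isobaric sum of unitary cuspidal representations. For $m\leq3$, it is compatible with the local Langlands correspondence at every place. Moreover:
\begin{enumerate}[(i)]
\item $\Sym^2\pi$ is cuspidal exactly when $\pi$ is not dihedral.
\item If $\pi$ is dihedral, then every cuspidal summand of $\Sym^3\pi$ lies in $\fF_1\cup\fF_2$. Otherwise, $\Sym^3\pi$ is either cuspidal or a sum of two twists of $\pi$.
\item If $\Sym^3\pi$ is cuspidal and has no nontrivial self-twist, then $\Sym^4\pi$ is cuspidal.
\end{enumerate}
\end{lemma}

Suppose that $\omega_\pi=\one$. By \cite{BB}, at each place $v$, either $\pi_v$ is tempered or
\begin{equation}
\label{eqn:theta}
\pi_v=\Ind(\nu,\nu^{-1}),\qquad |\nu|=|\cdot|_v^{r},\qquad |r|\leq\theta:=\tfrac7{64},
\end{equation}
for a character $\nu$ of $F_v^\times$. We will only need that $6\theta<\frac23$.

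Let $S$ consist of the archimedean places and the places at which $\pi$ ramifies. For $v\notin S$, let $A_v=\mathrm{diag}(t_v,t_v^{-1})$ be the Satake parameter of $\pi_v$. Since $t_v+t_v^{-1}$ is real, either $t_v$ is real or $|t_v|=1$. For a representation $R$ of $\SL_2(\mathbb{C})$, put
\[
L^S(s,R)=\prod_{v\notin S}\det(1-R(A_v)q_v^{-s})^{-1}.
\]
If the weights of $R$ lie in $[-6,6]$, then \eqref{eqn:theta} and absolute convergence show that
\begin{equation}
\label{eqn:abs}
L^S(s,R)\ \text{is holomorphic and nonzero for}\ \re(s)>\tfrac53.
\end{equation}

\subsection{Eisenstein series}
\label{subsec:Eis}

Let $G$ be a split semisimple group over $F$, with split maximal torus $T$ and standard maximal compact subgroup $K=\prod_vK_v$. Let $M\supset T$ be a Levi subgroup, and put $\mathfrak{a}_M^*=X^*(M)\otimes\mathbb{R}$. Let $\mathcal{P}(M)$ be the set of parabolic subgroups $P=MN_P$ with Levi factor $M$. For such $P$, let $\Sigma(P)\subset\mathfrak{a}_M^*$ be the set of indivisible roots of the connected center of $M$ on $N_P$.

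Let $\tau$ be a cuspidal automorphic representation of $M(\AF)$ that is trivial on the center. A $K$-finite vector $\phi$ in the space induced from $\tau$ gives a flat section $\phi_\lambda$ of the normalized induction $\Ind_P^G(\tau\otimes\lambda)$, for $\lambda\in\mathfrak{a}_M^*\otimes\mathbb{C}$. For $Q\in\mathcal{P}(M)$, define
\[
\mathcal{E}(g,\phi,\lambda)=\sum_{h\in P(F)\backslash G(F)}\phi_\lambda(hg),\qquad
(J_{Q|P}(\lambda)\phi)_\lambda(g)=\int_{(N_Q\cap N_P)(\AF)\backslash N_Q(\AF)}\phi_\lambda(ng)\,dn.
\]
Both continue meromorphically in $\lambda$ \cite[IV.1.8]{MW}. We say that $Q'$ is obtained from $Q$ by \emph{crossing} $\eta$ if $\Sigma(Q)\setminus\Sigma(Q')=\{\eta\}$. Any $Q$ can be reached from $P$ by crossing each root of $\Sigma(P)\setminus\Sigma(Q)$ exactly once, and $J_{Q|P}(\lambda)$ is the product of the operators attached to these crossings \cite[IV.4.1]{MW}.

\begin{lemma}
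\label{lem:L2}
Let $\lambda_0\in\mathfrak{a}_M^*$ lie on no root hyperplane, and let $f$ be a polynomial in $\lambda$. Suppose that for each $Q\in\mathcal{P}(M)$, the function $f(\lambda)J_{Q|P}(\lambda)\phi$ is holomorphic at $\lambda_0$, with value $\phi_Q$. Suppose also that some $\phi_Q$ is nonzero, and that $-\lambda_0$ lies in the interior of the cone spanned by $\Sigma(Q)$ whenever $\phi_Q\neq0$. Then $f(\lambda)\mathcal{E}(\cdot,\phi,\lambda)$ is holomorphic at $\lambda_0$, and its value there is a nonzero element of $L^2(G(F)\backslash G(\AF))$.
\end{lemma}

\begin{proof}
The series $\mathcal{E}$ has cuspidal components only along conjugates of members of $\mathcal{P}(M)$. Its constant term along $Q\in\mathcal{P}(M)$ is
\[
\sum_{w\in N_G(M)/M}(J_{w^{-1}Qw|P}(\lambda)\phi)_\lambda(w^{-1}g),
\]
and the term indexed by $w$ has exponent $w\lambda$ \cite[II.1.7]{MW}. An Eisenstein series has the same singularities as these constant terms \cite[I.4.10, IV.1.9]{MW}, so $f\mathcal{E}$ is holomorphic at $\lambda_0$. The exponents $w\lambda_0$ are distinct, so the terms cannot cancel and the value is nonzero. The condition on $-\lambda_0$ is Langlands's criterion for square-integrability \cite[I.4.11]{MW}.
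\end{proof}

\section{Preliminaries for the proof of Theorem \ref{thm:main}}

The main step is to transfer a real zero from one $L$-function to another.

\begin{proposition}
\label{prop:key}
Let $\pi\in\fF_2$ have trivial central character, and suppose that $\Sym^m\pi$ is cuspidal for $m\leq4$. If $\frac23<\beta<1$ and $L(\beta,\Sym^3\pi)=0$, then $L(\beta,\Sym^2\pi\times\Sym^3\pi)=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} for such $\pi$ and $\chi=\one$, assuming Proposition \ref{prop:key}]
Put $A=\Sym^2\pi$ and $\Pi=\Sym^3\pi$. These are self-dual and have trivial central characters. Since $V_2$ is a summand of $V_3\otimes V_3$, we have $C(A)\leq C(\Pi\times\Pi)$. Hence $\log(C(\one)C(A)C(\Pi))\ll\log C(\Pi)$ by \eqref{eqn:BH}. By Lemma \ref{lem:GHL} applied to $\one,A,\Pi$, there is an absolute $c\in(0,1)$ such that
\begin{equation}
\label{eqn:D}
D(s)=\zeta_F(s)L(s,A\times A)L(s,\Pi\times\Pi)\,L(s,A)^2L(s,\Pi)^2L(s,A\times\Pi)^2
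\end{equation}
has at most three real zeros with $\sigma\geq1-c/\log C(\Pi)$.

Suppose that $L(s,\Pi)$ has a zero $\beta$ in this interval. Then $\beta<1$, and $\beta>\frac23$ because $C(\Pi)\geq3^4$. Every factor in \eqref{eqn:D} is holomorphic at $\beta$. By Proposition \ref{prop:key}, $D(s)$ vanishes at $\beta$ to order at least four, a contradiction.
\end{proof}

\subsection{Earlier work}
\label{subsec:earlier}

The series \eqref{eqn:D} is the one prescribed by the method of Hoffstein and Ramakrishnan \cite{HR}. The difficulty is that
\[
L(s,A\times\Pi)/L(s,\Pi)=L(s,\pi)L(s,\pi,\Sym^5),
\]
and a pole of the symmetric fifth power $L$-function could cancel the zero at $\beta$. The results of \cite{KScusp} exclude such poles only for $\re(s)\geq1$. For the second and fourth symmetric powers, the analogous quotient is a symmetric square $L$-function on $\GL_3$ or $\GL_4$, which has an integral representation. This is what \cite{HL,RW} exploit. The quotient above is not of that form.

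A larger auxiliary series does not help. Consider
\[
\prod_{0\leq i,j\leq4}L(s,\Sym^i\pi\times\Sym^j\pi)^{c_{ij}},
\]
where the $c_{ij}\geq0$ are integers and $\sum c_{ij}U_iU_j\geq0$ on $[-2,2]$. The pole at $s=1$ has order $\sum_ic_{ii}$. The factors that are visibly divisible by $L(s,\Sym^3\pi)$ are those with $i+j=3$. With $\vartheta_k=2\pi k/5$, the sum
\[
\frac25\sum_{k=1}^4\sin^2\vartheta_k\;U_i(2\cos\vartheta_k)U_j(2\cos\vartheta_k)
=\frac15\sum_{k=0}^4\big(\cos(i-j)\vartheta_k-\cos(i+j+2)\vartheta_k\big)
\]
equals $1$ if $i=j\leq3$, equals $-1$ if $i+j=3$, and equals $0$ otherwise. (These are the weights in the Verlinde formula.) Therefore $\sum_{i+j=3}c_{ij}\leq\sum_ic_{ii}$, and the visible zeros never outnumber the poles.

We prove Proposition \ref{prop:key} by showing that a counterexample would produce a square-integrable automorphic form with a non-unitary local component. Deriving a contradiction in this way is the method of Kim \cite{Kim99} and of Kim and Shahidi \cite{KS99}, who used it with maximal parabolic subgroups to exclude poles. Here the parabolic subgroup has corank two, and the zero $\beta$ removes exactly those constant terms that would obstruct square-integrability. For the role of zeros of $L$-functions in iterated residues of Eisenstein series, see also \cite{KO} and \cite[Appendix III]{MW}.

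\subsection{The key Eisenstein series}
\label{subsec:E8}

Let $\pi$ be as in Proposition \ref{prop:key}, and let $G$ be the split group of type $E_8$. It is both adjoint and simply connected, and so is its dual group. We identify roots with coroots by the invariant inner product with $(\alpha,\alpha)=2$. We number the simple roots as in \cite{Bourbaki}, so that $\alpha_1,\alpha_3,\alpha_4,\dots,\alpha_8$ form a chain and $\alpha_2$ is joined to $\alpha_4$.

Let $M$ be the standard Levi subgroup obtained by deleting $\alpha_4$ and $\alpha_8$. Its center is a split torus of rank two, with quotient $\PGL_2\times\PGL_3\times\PGL_4$. By Hilbert's Theorem 90, the quotient map is surjective on rational, local and adelic points. Hence
\[
\tau=\pi\otimes\Sym^2\pi\otimes\Sym^3\pi
\]
pulls back to a cuspidal representation of $M(\AF)$ that is trivial on the center. Its Satake parameter at $v\notin S$ is the image of $A_v$ under
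\[
\iota=(V_1,V_2,V_3)\colon\SL_2(\mathbb{C})\longrightarrow\SL_2(\mathbb{C})\times\SL_3(\mathbb{C})\times\SL_4(\mathbb{C})\subset\widehat M.
\]
Let $H$ be the sum of the positive roots of $M$. Then $\iota(\mathrm{diag}(t,t^{-1}))$ acts on the root space of $\alpha$ by $t^{(\alpha,H)}$.

The plane $\mathfrak{a}_M^*$ is spanned by the fundamental weights $\varpi_4$ and $\varpi_8$. Write $[m,n]$ for the orthogonal projection of $m\alpha_4+n\alpha_8$ to this plane, so that
\[
(\lambda,[m,n])=mx+ny\qquad\text{for }\lambda=x\varpi_4+y\varpi_8.
\]
The tables in \cite[Planche VII]{Bourbaki} give
\begin{equation}
\label{eqn:weights}
\varpi_4=[30,6],\qquad\varpi_8=[6,2].
\end{equation}
Put $\gamma=[1,0]$, and put $\delta_j=[j,1]$ for $0\leq j\leq6$. For nonzero $\eta\in\mathfrak{a}_M^*$, let $R_\eta$ be the sum of the root spaces of the dual Lie algebra whose roots project to $\eta$. We view it as a representation of $\SL_2(\mathbb{C})$ through $\iota$. Note that $R_{-\eta}\cong R_\eta$.

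\begin{lemma}
\label{lem:table}
The positive roots outside $M$ project to the vectors in the following table.
\[
\begin{array}{c|c@{\qquad\qquad}c|c}
\eta&R_\eta&\eta&R_\eta\\\hline
\gamma&V_1\otimes V_2\otimes V_3&\delta_0,\ \delta_6&V_3\\
2\gamma&V_2\otimes(V_4\oplus V_0)&\delta_1,\ \delta_5&V_1\otimes V_2\\
3\gamma&V_1\otimes V_3&\delta_2,\ \delta_4&V_2\otimes V_3\\
4\gamma&V_2&\delta_3&V_1\otimes(V_4\oplus V_0)\\
&&2\delta_3&V_0
\end{array}
\]
Every root $\alpha$ satisfies $|(\alpha,H)|\leq6$, and exactly $14$ positive roots satisfy $(\alpha,H)=0$.
\end{lemma}

\begin{proof}
Grade $\mathfrak{e}_8$ by the coefficient of $\alpha_4$ modulo $6$. Deleting $\alpha_4$ from the extended Dynkin diagram shows that the part of degree $0$ is $\mathfrak{sl}_2\oplus\mathfrak{sl}_3\oplus\mathfrak{sl}_6$. For $1\leq m\leq5$, the part of degree $m$ is
\[
\wedge^{m\bmod2}\,\mathbb{C}^2\otimes\wedge^{m\bmod3}\,\mathbb{C}^3\otimes\wedge^m\mathbb{C}^6.
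\]
(The dimensions are $46+36+45+40+45+36=248$.) The simple roots of $\mathfrak{sl}_6$ are $\alpha_5,\dots,\alpha_8$ and the lowest root $-\varpi_8$. Thus $\mathbb{C}^6$ is the sum of $\mathbb{C}^4$ and two lines, whose projected weights differ from that of $\mathbb{C}^4$ by $[0,1]$ and $[-6,-1]$.

It follows that the spaces for $[m,0]$ and $[m,1]$ are obtained by replacing $\wedge^m\mathbb{C}^6$ with $\wedge^m\mathbb{C}^4$ and $\wedge^{m-1}\mathbb{C}^4$, respectively. The other summands belong to negative roots. The algebra $\mathfrak{sl}_6$ supplies four-dimensional spaces for $[0,1]$ and $[6,1]$, and a line for $[6,2]$. The table now follows from $\wedge^2V_2=V_2$, $\wedge^2V_3=V_4\oplus V_0$ and $\wedge^3V_3=V_3$.

The positive roots of $M$ have $(\alpha,H)\in\{2,4,6\}$, and all weights in the table lie in $[-6,6]$. The weight $0$ has multiplicities $6,4,2,1,1$ in $R_\gamma,R_{2\gamma},R_{3\gamma},R_{4\gamma},R_{2\delta_3}$. It does not occur in any $R_{\delta_j}$.
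\end{proof}

From now on, all sections are fixed by $K_v$ for $v\notin S$. For an indivisible root $\eta$, put
\[
c_\eta(z)=\prod_{k\geq1}\frac{L^S(kz,R_{k\eta})}{L^S(1+kz,R_{k\eta})}.
\]
With suitably normalized measures, the formula of Gindikin--Karpelevich and Langlands \cite{Langlands} reads
\begin{equation}
\label{eqn:GK}
J_{Q'|Q}(\lambda)=\Big(\prod_{\eta\in\Sigma(Q)\setminus\Sigma(Q')}c_\eta\big((\lambda,\eta)\big)\Big)\bigotimes_{v\in S}J_{Q'|Q,v}(\lambda),
\end{equation}
where $J_{Q'|Q,v}(\lambda)$ is the local intertwining integral.

\section{Proof of Theorem \ref{thm:main}: the main case}

In this section we prove Proposition \ref{prop:key}. Let $\frac23<\beta<1$ satisfy $L(\beta,\Sym^3\pi)=0$, and put
\[
\lambda_0=\varpi_4+(\beta-2)\varpi_8.
\]
This point lies on no root hyperplane. Let $P\in\mathcal{P}(M)$ be the parabolic subgroup for which it is dominant. The elements of $\Sigma(P)$ and their values at $\lambda_0$ are
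\begin{equation}
\label{eqn:values}
\begin{array}{c|cccccccc}
\eta&\delta_2&\delta_3&\delta_4&\delta_5&\delta_6&\gamma&-\delta_0&-\delta_1\\\hline
(\lambda_0,\eta)&\beta&1+\beta&2+\beta&3+\beta&4+\beta&1&2-\beta&1-\beta.
\end{array}
\end{equation}
By \eqref{eqn:weights}, we have $\lambda_0=[18+6\beta,\,2+2\beta]$. Hence
\begin{equation}
\label{eqn:lambda}
\lambda_0=(16+4\beta)\gamma+(2+2\beta)\delta_1,\qquad\|\lambda_0\|^2=12+2(1+\beta)^2>17.
\end{equation}

\subsection{The intertwining operators}

\begin{lemma}
\label{lem:local}
Let $v\in S$ and $Q,Q'\in\mathcal{P}(M)$.
\begin{enumerate}[(i)]
\item If $\re(\lambda,\eta)>\frac23$ for all $\eta\in\Sigma(Q)\setminus\Sigma(Q')$, then $J_{Q'|Q,v}$ is holomorphic at $\lambda$, and its value there is not the zero operator.
\item If $Q'$ is obtained from $Q$ by crossing $-\delta_1$, and $z=(\lambda,-\delta_1)$, then
\[
L(z,\pi_v)^{-1}L(z,\Sym^3\pi_v)^{-1}J_{Q'|Q,v}(\lambda)
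\]
is holomorphic for $\re(z)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\pi_v$ is tempered, then so is $\tau_v$. In that case the local integral converges absolutely as soon as $\re(\lambda,\eta)>0$ for all $\eta\in\Sigma(Q)\setminus\Sigma(Q')$; see \cite[Theorem 7.22]{Knapp} and \cite[\S IV.2]{Waldspurger}. Reciprocals of local $L$-factors are entire, so both holomorphy statements follow.

Otherwise, $\pi_v$ is as in \eqref{eqn:theta}. Then $\tau_v$ is the Langlands quotient of a principal series of $M(F_v)$. It therefore embeds in the principal series induced from a character $\xi$ of $T(F_v)$ which, up to conjugation by the Weyl group of $M$, satisfies $\xi\circ\alpha^\vee=\nu^{(\alpha,H)}$ for every root $\alpha$. By induction in stages, $J_{Q'|Q,v}(\lambda)$ is the restriction of an operator between principal series of $G(F_v)$. That operator is a product of operators for $\SL_2(F_v)$, one for each root that lies in $N_Q$ but not in $N_{Q'}$. The characters of $F_v^\times$ attached to these factors are
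\[
\mu=\nu^j|\cdot|_v^{k(\lambda,\eta)},\qquad\eta\in\Sigma(Q)\setminus\Sigma(Q'),\quad k\geq1,\quad j\ \text{a weight of}\ R_{k\eta},
\]
counted with multiplicity.

The $\SL_2$ integral attached to $\mu$ converges absolutely when $|\mu|$ is a positive power of $|\cdot|_v$, and it becomes entire after division by $L(0,\mu)$. Since $|j|\theta\leq6\theta<\frac23$, we obtain absolute convergence in (i). In (ii), we have $R_{-\delta_1}=V_1\oplus V_3$, so the product of the factors $L(0,\mu)$ is $L(z,\pi_v)L(z,\Sym^3\pi_v)$.

It remains to prove the nonvanishing in (i). Let $\overline N_Q$ be the unipotent radical opposite to $N_Q$. A smooth section supported in the open cell $Q\overline N_Q$ can be prescribed on $\overline N_Q(F_v)$ to be any compactly supported smooth function. Its image under $J_{Q'|Q,v}(\lambda)$, evaluated at the identity, is the integral of this function over $(N_{Q'}\cap\overline N_Q)(F_v)$, which can be made nonzero. The $K_v$-finite vectors are dense, so the operator is nonzero on one of them.
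\end{proof}

\begin{lemma}
\label{lem:global}
Let $Q'$ be obtained from $Q$ by crossing a root $\eta\in\Sigma(P)$.
\begin{enumerate}[(i)]
\item If $\eta\neq\gamma$, then $J_{Q'|Q}(\lambda)$ is holomorphic at $\lambda_0$.
\item If $\eta=-\delta_1$, then $J_{Q'|Q}(\lambda_0)=0$.
\item The function $c_\gamma(x)$ has a simple pole at $x=1$. If $\eta=\gamma$, then $(x-1)J_{Q'|Q}(\lambda)$ is holomorphic at $\lambda_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\eta\neq-\delta_1$. By \eqref{eqn:values} and Lemma \ref{lem:local}(i), the local operators in \eqref{eqn:GK} are holomorphic at $\lambda_0$. By \eqref{eqn:abs}, every $L$-function in $c_\eta$ is holomorphic and nonzero at the relevant point, with three possible exceptions. These are the numerators
\begin{align*}
L^S(z,R_{-\delta_0})&=L^S(z,\Sym^3\pi)&&\text{at }z=2-\beta,\\
L^S(z,R_{\delta_2})&=L^S(z,\Sym^2\pi\times\Sym^3\pi)&&\text{at }z=\beta,\\
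L^S(z,R_\gamma)&=L^S(z,\Sym^3\pi\times\Sym^3\pi)\,L^S(z,\pi\times\Sym^3\pi)&&\text{at }z=1.
\end{align*}
The first two are entire. In the third, the first factor has a simple pole at $z=1$, and the second factor is holomorphic and nonzero there. This proves (iii), and it proves (i) for $\eta\neq-\delta_1$.

Now let $\eta=-\delta_1$ and $z=(\lambda,\eta)$. Let $\Lambda(z)$ be the product of $L(z,\pi_v)L(z,\Sym^3\pi_v)$ over all places of $F$. This function is entire, and \eqref{eqn:GK} becomes
\[
J_{Q'|Q}(\lambda)=\frac{\Lambda(z)}{L^S(1+z,\pi)L^S(1+z,\Sym^3\pi)}\bigotimes_{v\in S}\frac{J_{Q'|Q,v}(\lambda)}{L(z,\pi_v)L(z,\Sym^3\pi_v)}.
\]
At $z=1-\beta>0$, the first denominator is nonzero, and the tensor product is holomorphic by Lemma \ref{lem:local}(ii). The archimedean factors of $\Lambda$ are finite at $\beta>3\theta$, so $\Lambda(\beta)=0$. Since $\pi$ and $\Sym^3\pi$ are self-dual, the functional equation gives $\Lambda(1-\beta)=0$. This proves (ii) and completes the proof of (i).
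\end{proof}

\subsection{A square-integrable residue}

\begin{lemma}
\label{lem:residue}
Suppose that $L(\beta,\Sym^2\pi\times\Sym^3\pi)\neq0$. Then for every $v\notin S$, the irreducible spherical subquotient of $\Ind_P^G(\tau_v\otimes\lambda_0)$ is unitarizable.
\end{lemma}

\begin{proof}
We verify the hypotheses of Lemma \ref{lem:L2} with $f(\lambda)=x-1$. Let $Q\in\mathcal{P}(M)$, and write $J_{Q|P}(\lambda)$ as a product over crossings. By Lemma \ref{lem:global}, $(x-1)J_{Q|P}(\lambda)\phi$ is holomorphic at $\lambda_0$. Its value $\phi_Q$ is zero if $\gamma$ is not crossed, and also if $-\delta_1$ is crossed. So if $\phi_Q\neq0$, then both $-\gamma$ and $-\delta_1$ belong to $\Sigma(Q)$. These two vectors are linearly independent, and by \eqref{eqn:lambda}, $-\lambda_0$ is a combination of them with positive coefficients. It therefore lies in the interior of the cone spanned by $\Sigma(Q)$.

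Next, take $Q$ to be opposite to the standard parabolic subgroup with Levi factor $M$. Then
\[
\Sigma(P)\setminus\Sigma(Q)=\{\delta_2,\delta_3,\delta_4,\delta_5,\delta_6,\gamma\}.
\]
We examine the factors in \eqref{eqn:GK} at $\lambda_0$. Those for $\delta_3,\dots,\delta_6$ are nonzero by \eqref{eqn:abs}. The factor $(x-1)c_\gamma(x)$ is nonzero at $x=1$ by Lemma \ref{lem:global}(iii). The Euler factors of $L(s,\Sym^2\pi\times\Sym^3\pi)$ are finite at $\beta>5\theta$, so our hypothesis gives $c_{\delta_2}(\beta)\neq0$. The local operators are nonzero by Lemma \ref{lem:local}(i). Hence $\phi$ can be chosen so that $\phi_Q\neq0$.

By Lemma \ref{lem:L2}, the value $\mathcal{R}$ of $(x-1)\mathcal{E}(\cdot,\phi,\lambda)$ at $\lambda_0$ is nonzero and square-integrable. For $v\notin S$, it is fixed by $K_v$, and the spherical Hecke algebra acts on it as on the spherical vector of $\Ind_P^G(\tau_v\otimes\lambda_0)$. The corresponding zonal spherical function is thus $g\mapsto\langle g\mathcal{R},\mathcal{R}\rangle/\langle\mathcal{R},\mathcal{R}\rangle$. This function is positive definite, which proves the lemma.
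\end{proof}

\subsection{A local obstruction to unitarity}

The next lemma is a special case of the reduction of Barbasch and Moy \cite{BM}. We include a proof, which uses the parabolic reduction argument described in \cite{Tadic}. The facts about Jacquet modules can be found in \cite{Casselman}.

\begin{lemma}
\label{lem:unitary}
Let $v$ be a finite place. Let $\xi=u\,|\cdot|_v^{\lambda}$, where $u$ is an unramified unitary character of $T(F_v)$ and $\lambda\in X^*(T)\otimes\mathbb{R}$. Suppose that $\{\alpha\colon u\circ\alpha^\vee=1\}$ is the root system of a Levi subgroup $L$, and let $\rho_L$ be half the sum of its positive roots. If the irreducible spherical representation $X$ of $G(F_v)$ attached to $\xi$ is unitarizable, then $\|\lambda\|\leq\|\rho_L\|$.
\end{lemma}

\begin{proof}
After conjugating, we may assume that $L$ is standard. Let $W$ and $W_L$ be the Weyl groups of $G$ and $L$. The dual group is simply connected, so by Steinberg's theorem the stabilizer of $u$ in $W$ is $W_L$. Let $Z$ be the irreducible spherical representation of $L(F_v)$ attached to $\xi$, and let $I$ be its normalized parabolic induction to $G(F_v)$. Write $r(\cdot)$ for the normalized Jacquet module along a Borel subgroup. By the geometric lemma, $\dim r(I)=[W:W_L]\dim r(Z)$.

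We first show that $I$ is irreducible. Let $Y\subset I$ be an irreducible subrepresentation. For $u'\in Wu$, let $m(u')$ count the characters in $r(Y)$ with unitary part $u'$, with multiplicity. We claim that $m(s_\alpha u')=m(u')$ for each simple root $\alpha$. This is clear if $s_\alpha u'=u'$. Otherwise, let $L_\alpha$ be the Levi subgroup with roots $\pm\alpha$, and let $\xi'$ be a character with unitary part $u'$ or $s_\alpha u'$. Then $s_\alpha\xi'\neq\xi'$ and $\xi'\circ\alpha^\vee\neq|\cdot|_v^{\pm1}$. So the principal series of $L_\alpha(F_v)$ induced from $\xi'$ is irreducible, with exponents $\xi'$ and $s_\alpha\xi'$. Computing $r(Y)$ in stages through $L_\alpha$ proves the claim.

Thus $m$ is constant on $Wu$. By Frobenius reciprocity, $Z$ is a quotient of the Jacquet module of $Y$ with respect to $L$. Every character in $r(Z)$ has unitary part $u$, so $m(u)\geq\dim r(Z)$. Consequently
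\[
\dim r(Y)=[W:W_L]\,m(u)\geq\dim r(I).
\]
A nonzero subquotient of a principal series has a nonzero Jacquet module, so $Y=I$. Since $I$ is spherical, $I\cong X$.

Because $X$ is unitarizable, some $w\in W$ sends $\xi$ to $\overline{\xi}^{\,-1}=u\,|\cdot|_v^{-\lambda}$. This $w$ fixes $u$, so it lies in $W_L$. Hence $Z$ carries a nondegenerate invariant Hermitian form $\langle\cdot,\cdot\rangle$. Integration over $K_v$ turns it into a nonzero invariant Hermitian form on $I$, which must be definite since $I$ is irreducible and unitarizable. For $e\in Z$, a section with small support and value $e$ at the identity has squared length equal to a positive multiple of $\langle e,e\rangle$. So the form on $Z$ is definite, and $Z$ is unitarizable.

The central character of $Z$ is therefore unitary, so $\lambda$ lies in the span of the roots of $L$. The spherical function of $Z$ is bounded. By Macdonald's theorem \cite[Theorem 4.7.1]{Macdonald}, applied to the derived group of $L$, the point $\lambda$ lies in the convex hull of $W_L\rho_L$. In particular, $\|\lambda\|\leq\|\rho_L\|$.
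\end{proof}

\subsection{Choosing the place}

We need one place at which the subgroup $L$ of Lemma \ref{lem:unitary} is small. We find it by a moment argument of the kind used in \cite{KScusp}. As in \cite{Thorner33,TZ}, the sign of the coefficients of the auxiliary series comes from a polynomial identity.

\begin{lemma}
\label{lem:place}
There is a place $v\notin S$ such that $|t_v|=1$ and $t_v^j\neq1$ for $1\leq j\leq6$.
\end{lemma}

\begin{proof}
Suppose not. Then for every $v\notin S$ and $\ell\geq1$, the number $t_v^\ell$ is real or is a root of unity of order at most $6$. So $X=t_v^\ell+t_v^{-\ell}$ satisfies $|X|\geq2$, or $X\in\{0,\pm1\}$, or $X^2+X-1=0$. In each case,
\[
p(X):=(4-X^2)X^2(X^2-1)(X^2+X-1)\leq0.
\]
Since $p\in\mathbb{Z}[X]$ has degree $8$, we can write $p=\sum_{0\leq i,j\leq4}c_{ij}U_iU_j$ with $c_{ij}\in\mathbb{Z}$. Put
\[
\mathcal{D}(s)=\prod_{0\leq i,j\leq4}L^S(s,\Sym^i\pi\times\Sym^j\pi)^{c_{ij}}.
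\]
For $\sigma>1$, we have
\[
\log\mathcal{D}(\sigma)=\sum_{v\notin S}\sum_{\ell\geq1}\frac{p(t_v^\ell+t_v^{-\ell})}{\ell q_v^{\ell\sigma}}\leq0.
\]
The representations $\Sym^i\pi$ with $i\leq4$ are cuspidal and self-dual, so the order of the pole of $\mathcal{D}(s)$ at $s=1$ is $\sum_ic_{ii}=\int p\,d\mu_{ST}$. The even part of $p$ is $-X^8+6X^6-9X^4+4X^2$, and the even moments of $\mu_{ST}$ are the Catalan numbers. The order is thus $-14+30-18+4=2$. Hence $\mathcal{D}(\sigma)\to\infty$ as $\sigma\to1^+$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Suppose that $L(\beta,\Sym^2\pi\times\Sym^3\pi)\neq0$, and let $v$ be given by Lemma \ref{lem:place}. By Lemma \ref{lem:residue}, the spherical representation attached to $u\,|\cdot|_v^{\lambda_0}$ is unitarizable, where $u$ is the unramified unitary character corresponding to $\iota(A_v)$.

The value of $u\circ\alpha^\vee$ at a uniformizer is $t_v^{(\alpha,H)}$. By Lemma \ref{lem:table} and the choice of $v$, it equals $1$ exactly when $(\alpha,H)=0$. These roots form the root system of a Levi subgroup $L$ with $14$ positive roots.

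An irreducible simply laced root system with $N$ positive roots and Coxeter number $h$ has $\|\rho\|^2=N(h+1)/6$. If $N\leq14$, then its type is $A_1$, $A_2$, $A_3$, $A_4$ or $D_4$, so $h\leq6$. Summing over the components of $L$ and applying Lemma \ref{lem:unitary}, we obtain
\[
\|\lambda_0\|^2\leq\|\rho_L\|^2\leq\frac{14\cdot7}{6}<17.
\]
This contradicts \eqref{eqn:lambda}.\qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:products}: the remaining cases}

In Sections \ref{subsec:noncusp} and \ref{subsec:cusp}, let $(\pi,\chi)\in\fF_2\times\fF_1$ be arbitrary and put $\Pi=\Sym^3\pi\otimes\chi$.

\subsection{$\Pi\notin\fF_4$}
\label{subsec:noncusp}

By Lemma \ref{lem:sym}(ii), the cuspidal summands of $\Pi$ lie in $\fF_1\cup\fF_2$, and they all lie in $\fF_2$ unless $\pi$ is dihedral. Each has conductor at most $C(\Pi)$. Theorem \ref{thm:main} follows in this case from Proposition \ref{prop:list}(i,ii).

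\subsection{$\Pi\in\fF_4$}
\label{subsec:cusp}

By Proposition \ref{prop:list}(i,iii), we may assume that $\Pi$ is self-dual and has no nontrivial self-twist. Since $\widetilde\Pi=\Pi\otimes(\omega_\pi^3\chi^2)^{-1}$, this forces $\omega_\pi^3\chi^2=\one$. Put $\pi_0=\pi\otimes\omega_\pi\chi$. Then
\[
\omega_{\pi_0}=\omega_\pi^3\chi^2=\one,\qquad\Sym^3\pi_0=\Sym^3\pi\otimes\omega_\pi^3\chi^3=\Pi.
\]
By Lemma \ref{lem:sym}, $\Sym^m\pi_0$ is cuspidal for $m\leq4$. This is the case deduced from Proposition \ref{prop:key}, so the proof of Theorem \ref{thm:main} is complete.\qed

\subsection{$\GL_2\times\GL_3$}

Let $(\pi,\pi')\in\fF_2\times\fF_3$. By Proposition \ref{prop:list}(iv), we may assume that $\pi'=\Sym^2\pi\otimes\chi$ for some $\chi\in\fF_1$. Then $\pi$ is not dihedral. Both factors on the right of \eqref{eqn:12} have conductor at most $C(\pi\times\pi')$. Theorem \ref{thm:products}(a) follows from Theorem \ref{thm:main}, Proposition \ref{prop:list}(ii) and \eqref{eqn:BH}.\qed

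\subsection{Triple products with $E=F^3$}
\label{subsec:split}

By Proposition \ref{prop:list}(v), we may assume after reordering that $\pi_2=\pi_1\otimes\psi$ for some $\psi\in\fF_1$. Then
\[
L(s,\pi_1\times\pi_2\times\pi_3)=L(s,\pi_3\otimes\omega_{\pi_1}\psi)\,L(s,\pi_3\times(\Sym^2\pi_1\otimes\psi)).
\]
Here $\Sym^2\pi_1\otimes\psi\in\fF_3$, and $C(\omega_{\pi_1}\psi)\,C(\Sym^2\pi_1\otimes\psi)=C(\pi_1\times\pi_2)$. This case of Theorem \ref{thm:products}(b) follows from part (a), Proposition \ref{prop:list}(ii) and \eqref{eqn:BH}.

\subsection{Triple products with $E\neq F^3$}

Piatetski-Shapiro and Rallis \cite{PSR} and Ikeda \cite[\S2]{Ikeda} proved that the Rankin triple $L$-function of a unitary cuspidal representation is holomorphic for $\frac12<\re(s)<1$. The same holds for its twist by any $\chi\in\fF_1$. Indeed, $\chi$ extends to a unitary idele class character $\chi'$ of $E$, and the twist is $L(s,\pi\otimes\chi',\As)$. The local factors are holomorphic and nonzero for $\re(s)>3\theta$, so in this strip we may ignore finitely many of them.

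Let $F'$ be the splitting field of $E$. There is a tower $F=F_0\subset F_1\subset F_2=F'$ of cyclic extensions, which may be trivial. The degree of $F'$ over each field $E_i$ is at most two. So $\pi$ has a base change $\pi^{(j)}$ to $E\otimes_FF_j$ \cite{AC}, each of whose components comes from some $\pi_i$ by an extension of degree at most two. A non-dihedral cusp form on $\GL_2$ remains cuspidal under quadratic base change, as does every cusp form on $\GL_3$. By Lemma \ref{lem:sym}(i), the components of $\pi^{(j)}$ are therefore cuspidal and non-dihedral.

Tensor induction commutes with restriction to $F_{j+1}$. Up to finitely many Euler factors, we thus have
\[
L(s,\pi^{(j+1)},\As)=\prod_{\chi}L(s,\pi^{(j)},\As\otimes\chi),
\]
where $\chi$ runs over the characters of $\mathrm{Gal}(F_{j+1}/F_j)$. Every factor is holomorphic on $(\frac12,1)$. Hence a zero of $L(s,\pi,\As)$ in $(\frac12,1)$ is also a zero of $L(s,\pi^{(2)},\As)$. The same is true on $[1,\infty)$, since for non-dihedral representations the factors have no poles there either \cite[\S2]{Ikeda}.

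Now $E\otimes_FF'=(F')^3$, and $\log D_{F'}\ll\sum_i\log D_{E_i}$. It follows that $\log C(\pi^{(2)})\ll\log C(\pi)$. The constant in Section \ref{subsec:split} does not depend on the base field, so applying that case over $F'$ completes the proof of Theorem \ref{thm:products}.\qed

\end{document}
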